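# The Shafarevich–Tate conjecture implies the parity conjecture for all abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming finiteness of Tate–Shafarevich groups, we prove that the root number gives the parity of the Mordell–Weil rank of every abelian variety over every number field. The main construction is unconditional: after an extension of odd degree, any abelian variety can be glued along its ℓ-torsion to a Weil restriction of elliptic curves.

## 1. Introduction

Let $A$ be an abelian variety over a number field $K$, with global root number $w(A/K)$. The Birch–Swinnerton-Dyer conjecture predicts the *parity conjecture*
$$(-1)^{\operatorname{rk}A(K)}=w(A/K).$$
The *$p$-parity conjecture* is the same statement for the $p^\infty$-Selmer corank. It has been an open problem to deduce the parity conjecture from finiteness of Tate–Shafarevich groups. The best previous results are these.

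* T. and V. Dokchitser [DD] did so for elliptic curves.
* V. Dokchitser and Maistret [DM] did so for semistable principally polarised surfaces. For Jacobians, they require the curve to have good ordinary reduction above 2.
* In higher dimension, $p$-parity is known in special families, under local hypotheses. These include varieties with a suitable isogeny [CFKS], hyperelliptic Jacobians over quadratic extensions [Mo], and varieties with real multiplication over totally real fields [N13, N18]. For recent results comparing congruent representations, see [BKNO, GJS].
* V. Dokchitser, Green, Konstantinou and Morgan [DGKM] gave a local formula for the rank parity of any Jacobian, assuming finiteness of Ш. They left its agreement with the root number open.

We solve the problem with no restriction on dimension, polarisation, reduction or base field.

**Theorem 1.** *Let $A$ be an abelian variety over a number field $K$. Assume that $\text{Ш}(B/L)[p^\infty]$ is finite for all primes $p$ and all number fields $L$, whenever $B/L$ is*

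1. *a base change of $A$,*
2. *an elliptic curve, or*
3. *an abelian variety with real multiplication.*

*Then $(-1)^{\operatorname{rk}A(K)}=w(A/K)$. If $A$ is semistable at all places of odd residue characteristic, assumption 3 is not needed.*

For example, the Shafarevich–Tate conjecture implies that every abelian variety with root number $-1$ has infinitely many rational points. Unlike [DD] and [DM], we use finiteness of Ш for auxiliary varieties as well as for $A$. The next theorem is unconditional.

**Theorem 2.** *Let $A/K$ have dimension $g$ and a polarisation of degree prime to a prime $\ell\equiv\pm3\pmod 8$.*

*(a) There are an extension $K'/K$ of odd degree, an étale $K'$-algebra $R$ of degree $g$, and an elliptic curve $E/R$ such that $A'=\operatorname{Res}_{R/K'}E$ admits an anti-isometry $A[\ell]\to A'[\ell]$ over $K'$.*

*(b) Suppose also that $\ell\equiv5\pmod 8$ and that $A$ has good reduction above $\ell$. Let $F/K$ be a finite Galois extension that contains $K'$, splits $R$, and makes $A'[3\ell]$ rational. If $K'\subset L\subset F$ and $[F:L]$ is a power of 2, then $\ell$-parity holds for $A/L$ if and only if it holds for $A'/L$.*

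**Method.** Following Frey–Kani and Kuhn, Bruin and Doerksen [BD] glue elliptic curves along an anti-isometry of their $n$-torsion. They detect the required structure by placing the Galois group in a stabiliser inside a symplectic group, and they parametrise the gluing partners by a twisted modular curve $X_E^-(n)$. Section 3 carries this idea to arbitrary dimension. Section 4 compares parities using the gluing isogeny. Sections 5 and 6 descend to $K$ by computing one sign at two different primes.

Gluing was applied to parity for pairs of elliptic curves in [CFKS, GM]. Reduction to 2-groups appears, for semistable principally polarised varieties, in [DM, Appendix B]. The idea of proving local identities over totally real fields comes from [DD].

## 2. Tools

Fix isomorphisms $\overline{\mathbb Q}_p\cong\mathbb C$. A $p$-adic Galois representation $V$ is *symplectic* if it has a non-degenerate equivariant alternating pairing with values in the Tate twist of its coefficient field. For a geometric symplectic representation $V$ of $G_K$, put
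$$\chi(K,V)=\dim H^1_f(K,V)-\dim H^0(K,V).$$
Write $w_v(V)=\pm1$ for its root number at a finite place $v\nmid p$. For an abelian variety, $\chi$ is the $p^\infty$-Selmer corank, and each archimedean root number is $(-1)^{\dim A}$.

Let $p$ be odd. Let $T\subset V$ and $T'\subset V'$ be stable self-dual lattices, with an equivariant isometry between their reductions. The groups $H^1_f(K_v,T)$ and $H^1_f(K_v,T')$ have Lagrangian images $\mathcal F_v,\mathcal F'_v$ in the quadratic space $H^1(K_v,\overline T)$. For Tate modules of abelian varieties, these are the Kummer images. Following Mazur and Rubin [MR], put
$$\delta_v(T,T')=\dim \mathcal F_v/(\mathcal F_v\cap\mathcal F'_v)\pmod 2 .$$
This distance between Lagrangians is additive modulo 2.

**Fact A** ([MR], [N13, §1], [N15]). *We have $\chi(K,V)-\chi(K,V')\equiv\sum_v\delta_v(T,T')\pmod2$. For finite $v\nmid p$, we have $(-1)^{\delta_v(T,T')}=w_v(V)w_v(V')$.*

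**Fact B** ([DD, Theorem 1.2]). *The parity conjecture holds for an elliptic curve $E/L$ if $\text{Ш}(E/L(E[2]))$ has finite 2- and 3-primary parts.*

We say $B/L$ has *real multiplication* if $\operatorname{End}_L(B)\otimes\mathbb Q$ contains a totally real field $H$ of degree $\dim B$. An embedding $\iota:H\to\mathbb C$ then gives two-dimensional symplectic representations $V_p(B,\iota)$.

**Fact C** ([N13, Theorem 4.3]; more generally [N18]). *Let $B$ have real multiplication over a totally real field $L$, and suppose it does not have potentially good reduction everywhere. For odd $p$, the sign $(-1)^{\chi(L,V_p(B,\iota))}$ is the global root number of $(B,\iota)$.*

**Fact D** ([Ma]). *Every symplectic character of a finite group has the form $\xi+\bar\xi+\sum n_i\operatorname{Ind}\sigma_i$. Here $\xi$ is a virtual character, $n_i\in\mathbb Z$, and the $\sigma_i$ are irreducible two-dimensional symplectic characters of subgroups.*

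Call two representations *congruent* if their semisimplified reductions are isomorphic. The following standard lemma lets us apply Fact A to any congruent pair.

**Lemma 2.1.** *Let $p$ be odd, and let $V$ be symplectic or orthogonal. After a finite extension of coefficients, $V$ has a stable self-dual lattice with semisimple reduction. For congruent representations of the same type, these reductions become equivariantly isometric after a further extension.*

*Proof.* Let $\pi$ be a uniformiser. Choose a stable lattice $T$ maximal subject to $T\subset T^\vee$. If $T^\vee/T$ had exponent $\pi^m$ with $m\ge2$, then $T+\pi^{m-1}T^\vee$ would contradict maximality. So $\pi T^\vee\subset T$, and after adjoining $\sqrt\pi$ the lattice $T+\sqrt\pi\,T^\vee$ is self-dual. Rename this lattice $T$ and the new uniformiser $\pi$.

Let $C\subset\overline T$ be a maximal stable isotropic subspace. Every simple submodule of $C^\perp/C$ is non-degenerate and splits off, so $C^\perp/C$ is semisimple. A composition series of $C$, with its orthogonal complements, gives a stable flag. Lift a splitting of this flag to $T=\bigoplus_{i=-r}^rT_i$, where $T_i$ pairs only with $T_{-i}$. Rescale $T_i$ by $\pi^{i/(2r+1)}$. The new lattice is stable and self-dual, and its reduction is the associated graded module, which is semisimple.

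Finally, two invariant non-degenerate forms of the same type on one module differ by a self-adjoint equivariant automorphism $a$. Over $\overline{\mathbb F}_p$, some polynomial in $a$ is a square root of $a$. This square root is the required isometry. ∎

## 3. Gluing: proof of Theorem 2(a)

The number of unordered decompositions of $A[\ell]$ into $g$ mutually orthogonal symplectic planes is
$$\frac{|\mathrm{Sp}_{2g}(\mathbb F_\ell)|}{|\mathrm{SL}_2(\mathbb F_\ell)|^g\,g!}.$$
This is odd, because $v_2(\ell^{2i}-1)=v_2(\ell^2-1)+v_2(i)$. So some decomposition is Galois-stable over an extension $K_0/K$ of odd degree. The Galois set of its planes defines an étale $K_0$-algebra $R_0=\prod R_i$ of degree $g$. We obtain an orthogonal decomposition
$$A[\ell]=\bigoplus_i\operatorname{Ind}_{R_i}^{K_0}W_i,$$
where each $W_i$ is a plane with a $\mu_\ell$-valued symplectic pairing.

Let $Y_i/R_i$ be the moduli space of elliptic curves $E$ with an anti-isometry $W_i\to E[\ell]$. It is a twist of the geometrically connected curve $Y(\ell)$. Since $\ell\ge3$, it carries a universal elliptic curve. Hence the Hodge bundle $\omega$ on its smooth compactification is defined over $R_i$.

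The discriminant is a section of $\omega^{12}$. It vanishes to order $\ell$ at each of the $(\ell^2-1)/2$ geometric cusps, and nowhere else. Thus
$$\deg\omega=\ell(\ell^2-1)/24,$$
which is odd when $\ell\equiv\pm3\pmod8$. Moving a divisor of $\omega$ away from the cusps, we find a closed point $Z_i\subset Y_i$ of odd degree $d_i$.

The finite étale $K_0$-scheme $\prod_i\operatorname{Res}_{R_i/K_0}Z_i$ has odd degree $\prod d_i^{[R_i:K_0]}$. It therefore has a point over an extension $K'/K_0$ of odd degree. This point gives an elliptic curve over $R=R_0\otimes_{K_0}K'$ with the required anti-isometry. ∎

## 4. The places above ℓ: proof of Theorem 2(b)

Negating one pairing turns an anti-isometry into an isometry, so Fact A applies to $A$ and $A'$ over $L$. Their archimedean root numbers agree. Theorem 2(b) therefore follows from the next proposition. Nekovář [N18] treats the case of tame abelian extensions, also using Breuil–Kisin modules. We need non-abelian extensions as well.

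**Proposition 4.1.** *Let $\ell\equiv5\pmod8$, let $k/\mathbb Q_\ell$ be finite, and let $k'/k$ be Galois of 2-power degree. Let $A/k$ have dimension $g$, good reduction, and a polarisation of degree prime to $\ell$. Let $A'=\prod_i\operatorname{Res}_{k_i/k}E_i$, where $k\subset k_i\subset k'$ and the $E_i$ are elliptic curves with $E_i[3\ell]\subset E_i(k')$. For any anti-isometry $\alpha:A[\ell]\to A'[\ell]$ over $k$,*
$$(-1)^{\delta(A,A')}=w(A/k)\,w(A'/k).$$

*Proof.* Let $e_0,f_0$ be the ramification index and residue degree of $k/\mathbb Q_\ell$. Let $r_i,f_i$ be those of $k_i/k$.

We have $w(A/k)=1$. Induction changes the root number of $E_i$ by $\det(\operatorname{Ind}_{k_i}^k1)(-1)$. This is 1, since $-1$ is a square in $k$. Hence $w(A'/k)=\prod w(E_i/k_i)$. We use the formulas for these root numbers in [R, Theorem 2].

**Step 1: reduction to potentially good reduction.** Suppose $E_i$ is the twist of a Tate curve by a character $\eta$ with $\eta^2=1$. Galois acts on $E_i[\ell]$ through a 2-group. Therefore $E_i[\ell]=(\mu_\ell\oplus\mathbb Z/\ell)\otimes\eta$, and $\eta$ is trivial over $k'$.

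Let $E_0/\mathbb Z_\ell$ be the canonical lift of an elliptic curve over $\mathbb F_\ell$ with $\ell$ points. Then $E_0[\ell]=\mu_\ell\oplus\mathbb Z/\ell$ as a group scheme. Choose an isometry $E_i[\ell]\cong E_0^\eta[\ell]$ respecting the two summands.

Over $M=k_i(\eta)$, the two Kummer images are
$$M^\times/\ell\qquad\text{and}\qquad \mathcal O_M^\times/\ell\ \oplus\ H^1_{\rm ur}(M,\mathbb Z/\ell).$$
The first modulo their intersection is $\mathbb Z/\ell$, with trivial Galois action. Taking $\eta$-eigenspaces shows that $\delta(E_i,E_0^\eta)=1$ exactly when $\eta=1$. Also $w(E_0^\eta/k_i)=1$, while $w(E_i/k_i)=-1$ exactly when $\eta=1$. By Shapiro's lemma and additivity of $\delta$, we may replace $E_i$ by $E_0^\eta$.

The remaining $E_i$ have good reduction over $k'$, because their 3-torsion is rational there. So we may assume all $E_i$ have good reduction over $k'$. The inertia group of $k_i$ then acts on the 2-adic Tate module of $E_i$ through a group of order $m_i\in\{1,2,4\}$. Since $\left(\frac{-1}\ell\right)=1$ and $\left(\frac{-2}\ell\right)=-1$,
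$$w(A'/k)=(-1)^{f_0N},\qquad N=\sum_{m_i=4}f_i.\tag{1}$$

**Step 2: the gluing isogeny.** Let $B=A\times A'$, let $C$ be the graph of $\alpha$, and let $\phi:B\to B_1=B/C$. On $k$-points, the kernel of $\phi$ is $A(k)[\ell]$. Its cokernel is
$$\ker\big(H^1(k,C)\to H^1(k,B)\big)=\mathcal F\cap\mathcal F'.$$

Let $n$ be the $\mathcal O_k$-length of the cokernel of $\phi$ on the Lie algebras of the Néron models. By [S, Lemma 3.8],
$$\frac{|\mathcal F\cap\mathcal F'|}{|A(k)[\ell]|}=\ell^{f_0n}\,\frac{c(B_1)}{c(B)},$$
where $c$ is the Tamagawa number. Both varieties have good reduction over $k'$, so their component groups are killed by $[k':k]$ [ELL]. The Tamagawa numbers are therefore prime to $\ell$. Since $\dim\mathcal F=\dim A(k)[\ell]+ge_0f_0$, we get
$$\delta(A,A')\equiv f_0(ge_0-n)\pmod 2.$$
By (1), it suffices to prove
$$n\equiv ge_0+N\pmod2.\tag{2}$$

Replace $k,k'$ by the completions of their maximal unramified extensions. This does not change $n$. Write $\mathcal O,\mathcal O'$ for their rings of integers and $\kappa$ for the residue field. Now $\Gamma=\operatorname{Gal}(k'/k)$ is cyclic of 2-power order $e$. Choose a uniformiser $\varpi$ of $k'$ with $\varpi^e\in k$, and put $\theta(\gamma)=\gamma\varpi/\varpi$.

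Let $\mathcal A,\mathcal B,\mathcal B_1$ be the abelian schemes over $\mathcal O'$ extending $A,B,B_1$, and let $\mathcal C=\ker(\mathcal B\to\mathcal B_1)$. Write $\omega$ for cotangent modules at the identity.

By [E, Theorem 4.2], the Néron model of $B$ has Lie algebra $(\operatorname{Lie}\mathcal B)^\Gamma$. Choose an $\mathcal O'$-basis of $\operatorname{Lie}\mathcal B$ consisting of $\Gamma$-eigenvectors. It shows that the dual of $(\operatorname{Lie}\mathcal B)^\Gamma$ contains $\omega_{\mathcal B}^\Gamma$, with colength the number of non-trivial eigencharacters. This number is the codimension of the $\Gamma$-fixed subgroup of $\mathcal B_\kappa$, so it is the same for $\mathcal B_1$. Taking invariants in $0\to\omega_{\mathcal B_1}\to\omega_{\mathcal B}\to\omega_{\mathcal C}\to0$ now gives
$$n=\dim_\kappa\omega_{\mathcal C}^\Gamma.\tag{3}$$

**Step 3: an invariant of the generic fibre.** We use the contravariant Breuil–Kisin functor [K, §§2.2–2.3]; see also [T, §3]. To a finite flat group scheme $\mathcal G/\mathcal O'$ killed by $\ell$, it attaches a finite free $\kappa[[u]]$-module $\mathfrak M(\mathcal G)$ with an injection $\varphi^*\mathfrak M\hookrightarrow\mathfrak M$. Here $\varphi$ is the $\ell$-power map. It has these properties:

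* $\mathfrak M/\varphi^*\mathfrak M\cong\omega_{\mathcal G}$.
* The Frobenius twist of $\mathfrak M/u\mathfrak M$ is the Dieudonné module of $\mathcal G_\kappa$.
* A morphism that is an isomorphism on generic fibres induces an isomorphism after inverting $u$.

The action $\gamma(u)=\theta(\gamma)u$ on $W(\kappa)[[u]]$ commutes with Frobenius and fixes the Eisenstein polynomial of $\varpi$. Descent data on $\mathcal G$ therefore give a semilinear $\Gamma$-action on $\mathfrak M$, and the identifications above are equivariant (compare [CEGS]).

Define a homomorphism $s$ from the Grothendieck group of $\kappa[\Gamma]$-modules to $\mathbb Z/2$ by
$$s(\theta^b)=\lfloor\ell b/e\rfloor-\lfloor b/e\rfloor .$$
It is well defined because $\ell-1$ is even. Since $e\mid b$ if and only if $e\mid\ell b$, both floors may be replaced by ceilings. Consequently $s(x^\vee)=s(x)$, and
$$s(\theta^{b+1})-s(\theta^b)\equiv\#\{0\le j<\ell:e\mid\ell b+j\}-\mathbf 1_{e\mid b}.\tag{4}$$
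Put
$$I(\mathfrak M)=\dim(\mathfrak M/\varphi^*\mathfrak M)^\Gamma+s(\mathfrak M/u\mathfrak M)\pmod2.$$

We claim that $I(\mathfrak M)=I(\mathfrak N)$ for any inclusion $\mathfrak M\subset\mathfrak N$ compatible with $\varphi$ and $\Gamma$ whose quotient $Q$ has finite length. In the Grothendieck group,
$$[\mathfrak M/\varphi^*\mathfrak M]-[\mathfrak N/\varphi^*\mathfrak N]=[\varphi^*Q]-[Q],$$
$$[\mathfrak M/u\mathfrak M]-[\mathfrak N/u\mathfrak N]=\theta[Q]-[Q].$$
A composition factor $\theta^b$ of $Q$ contributes $\sum_{j=0}^{\ell-1}\theta^{\ell b+j}$ to $\varphi^*Q$. So the claim follows from (4).

The projection $\mathcal C\to\mathcal A[\ell]$ is an isomorphism on generic fibres. Hence $I(\mathfrak M(\mathcal C))=I(\mathfrak M(\mathcal A[\ell]))$. The latter equals $ge_0$, because $\mathcal A$ descends to an abelian scheme over $\mathcal O$. Put $x=[\mathfrak M(\mathcal C)/u\mathfrak M(\mathcal C)]$. Then (3) gives
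$$n\equiv ge_0+s(x)\pmod2.\tag{5}$$

**Step 4: computing $s(x)$.** Since $\alpha$ is an anti-isometry, $C$ is Lagrangian. So $\mathcal B[\ell]/\mathcal C$ is equivariantly the Cartier dual of $\mathcal C$.

An automorphism of $\mathcal B_\kappa$ has the same characteristic polynomial on the Dieudonné module and on the 2-adic Tate module, and this polynomial is rational. Thus $x+x^\vee$ is the inertia character of $B$ on its 2-adic Tate module; by rationality, the Frobenius twist has no effect. This says that
$$x+x^\vee=y+y^\vee,\qquad y=g\cdot1+\sum_if_i\operatorname{Ind}_{\Gamma_i}^\Gamma\psi_i,$$
where $\Gamma_i$ has index $r_i$ and $\psi_i$ has order $m_i$. Hence $x-y$ is a sum of terms $\theta^b-\theta^{-b}$, and $s(x)=s(y)$.

Put $a=1/m_i$. Up to duality, $\operatorname{Ind}\psi_i$ is the sum of the $\theta^b$ with $b/e=(a+j)/r_i$ for $0\le j<r_i$. For coprime positive integers $t,r$ and real $z$, one has
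$$\sum_{j=0}^{r-1}\Big\lfloor\frac{z+tj}r\Big\rfloor=\lfloor z\rfloor+\frac{(t-1)(r-1)}2.$$
Therefore
$$s(\operatorname{Ind}\psi_i)\equiv\lfloor\ell a\rfloor-\lfloor a\rfloor+\frac{(\ell-1)(r_i-1)}2.$$
As $\ell\equiv5\pmod8$, this is odd exactly when $m_i=4$. So $s(x)\equiv N$, and (5) proves (2). ∎

## 5. Comparing two primes

From now on, assume the hypotheses of Theorem 1.

A *system* over $K$ is a family $V=(V_p)_p$ of geometric symplectic representations of a common dimension $2h$, with two properties:

* At each finite place $v$, the Frobenius-semisimple Weil–Deligne representation $\mathrm{WD}_v(V)$ of $V_p$ is independent of $p$ for $v\nmid p$.
* For each finite $L/K$, the number $\chi(L,V)=\chi(L,V_p)$ is independent of $p$.

The variety $A$ gives a system $V(A)$. So does a pair $(B,\iota)$ attached to a Hilbert newform of parallel weight two and trivial character. In both cases, finiteness of Ш gives the second property. Systems are closed under sums, restriction and induction.

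Use $\mathrm{WD}_v(V)$ to define $w_v(V)$ at every finite place, and put $w_v(V)=(-1)^h$ at infinite places. Set
$$\Delta(V/L)=(-1)^{\chi(L,V)}\prod_{v\text{ of }L}w_v(V).$$
This sign is multiplicative in $V$. It is invariant under induction, by Shapiro's lemma and inductivity of global root numbers. Our goal is $\Delta(V(A)/K)=1$.

For a finite $G_K$-set $X$, put $\Delta(V/X)=\Delta(V\otimes\mathbb Q[X]/K)$. This is the product of the $\Delta(V/L)$ over the fields $L$ corresponding to the orbits of $X$.

Fix $n\ge1$ and an odd prime $p$. A *$p$-relation* is a pair $(X,Y)$ of finite $S_n$-sets on which every element of order prime to $p$ has equally many fixed points. Then $|X|=|Y|$, and the orthogonal representations $\mathbb Q_p[X]$ and $\mathbb Q_p[Y]$ are congruent. Fix a $p$-relation. For $\rho:G_K\to S_n$, write $X_\rho,Y_\rho$ for the resulting Galois sets.

We will use the following approximation fact. Homomorphisms $G_{K_v}\to S_n$ at finitely many places are, up to conjugacy, the restrictions of one global homomorphism. To see this, approximate separable polynomials of degree $n$ and apply Krasner's lemma.

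**Lemma 5.1.** *Let $V$ be a system over $K$. There are signs $d(V;k,\rho_k)$, defined for finite extensions $k$ of $p$-adic completions of $K$ and conjugacy classes of maps $\rho_k:G_k\to S_n$, such that*
$$\Delta(V/X_\rho)\,\Delta(V/Y_\rho)=\prod_{v\mid p}d(V;L_v,\rho_v)$$
*for every finite $L/K$ and every $\rho:G_L\to S_n$. If $\rho_k$ is trivial, then $d(V;k,\rho_k)=1$.*

*Proof.* By Lemma 2.1, fix self-dual lattices $T\subset V_p$ and $\Lambda_X,\Lambda_Y$ in the two permutation representations. Also fix an $S_n$-equivariant isometry $\overline\Lambda_X\cong\overline\Lambda_Y$. Define
$$d(V;k,\rho_k)=(-1)^{\delta_k(T\otimes\Lambda_X,\,T\otimes\Lambda_Y)}\,w_k(V\otimes\mathbb Q[X])\,w_k(V\otimes\mathbb Q[Y]).$$
The product formula is Fact A. If $\rho_k$ is trivial, the isometry identifies the two local conditions, and both root numbers equal $w_k(V)^{|X|}$. ∎

We will not compute these signs directly. The next lemma evaluates the same product using a second prime $q$.

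**Lemma 5.2.** *Let $V$ be a system over $K$ and $q$ an odd prime. Suppose that $V_q$ is congruent to $U\oplus U^\vee(1)$, where $U$ has finite image. If $\rho:G_K\to S_n$ is trivial at every place above $q$, then $\Delta(V/X_\rho)=\Delta(V/Y_\rho)$.*

*Proof.* Put $V'=U\oplus U^\vee(1)$, with its hyperbolic symplectic form. By Lemma 2.1, fix self-dual lattices $T\subset V_q$ and $T'\subset V'$ and an isometry of their reductions.

Let $L/K$ be finite. Finiteness of class groups and Dirichlet's unit theorem give
$$\chi(L,V')=\sum_{v\mid\infty}\dim U^{G_{L_v}}-2\dim U^{G_L}.$$
Global reciprocity for $\det U$ then gives
$$(-1)^{\chi(L,V')}=\prod_{v\mid\infty}(-1)^{\dim U}\prod_{v\nmid\infty}(\det U_v)(-1).$$
For finite $v\nmid q$, we have $w_v(V')=(\det U_v)(-1)$. Fact A now yields
$$\Delta(V/L)=\prod_{v\mid q}(-1)^{\delta_v(T,T')}\,w_v(V)\,(\det U_v)(-1).$$
Each factor depends only on $L_v$ as an extension of the corresponding completion of $K$. Above $q$, both $X_\rho$ and $Y_\rho$ are trivial Galois sets of the same size. The two products therefore agree. ∎

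Write $|\cdot|$ for the character of a local Weil group corresponding to the Tate twist.

**Lemma 5.3.** *Let $k/\mathbb Q_p$ be finite. Let $\sigma:G_k\to\mathrm{SL}_2(\mathbb C)$ be irreducible with finite image. There are a totally real number field $F$, dense in $k$, and a system $W$ over $F$ such that:*

1. *the Weil–Deligne representation of $W$ over $k$ is $\sigma\otimes|\cdot|^{1/2}$;*
2. *$d(W;k,\rho_k)=1$ for every $\rho_k$.*

*Proof.* By approximation, choose a totally real $F$ with a place $v$ such that $F_v=k$. Choose a totally definite quaternion algebra $D/F$ that is split at $v$ and ramified at some finite place $v'$. Put $G=D^\times/\mathbb G_m$. Let $\pi_v$ be the supercuspidal representation of $\mathrm{PGL}_2(k)$ with parameter $\sigma$.

We globalise $\pi_v$ by the usual Poincaré series. Define a compactly supported function $f=\prod f_u$ on $G(\mathbb A_F)$ as follows. At $v$, take a matrix coefficient of $\pi_v$ with $f_v(1)=1$. At $v'$ and at infinity, where the groups are compact, take $f_u=1$. Elsewhere take characteristic functions of compact open subgroups. Shrink one of these subgroups until the support of $f$ meets $G(F)$ only in 1.

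The function $\sum_{\gamma\in G(F)}f(\gamma x)$ is then non-zero. So some automorphic representation of $G$ has component $\pi_v$ at $v$ and is trivial at $v'$ and at infinity. Its Jacquet–Langlands transfer is a Hilbert newform of parallel weight two and trivial character, which is Steinberg at $v'$.

This form occurs on a Shimura curve, so it has an associated pair $(B,\iota)$ with real multiplication. Let $W$ be its system. Local–global compatibility [C] gives assertion 1. It also shows that $B$ does not have potentially good reduction at $v'$.

Given $\rho_k$, choose $\rho:G_F\to S_n$ that restricts to it at $v$ and is trivial at infinity and at all other places above $p$. The orbits of $X_\rho$ and $Y_\rho$ correspond to totally real fields. Fact C gives $\Delta(W/X_\rho)=\Delta(W/Y_\rho)=1$. Lemma 5.1 gives assertion 2. ∎

**Proposition 5.4.** *For every $\rho:G_K\to S_n$, we have $\Delta(V(A)/X_\rho)=\Delta(V(A)/Y_\rho)$.*

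*Proof.* Fix $v\mid p$ and put $k=K_v$. By Lemma 5.1, it suffices to show that $d(V(A);k,\rho_v)=1$.

**Step 1: making the local representation hyperbolic.** Let $\sigma_A$ be the semisimple Weil representation underlying $\mathrm{WD}_v(V(A))\otimes|\cdot|^{-1/2}$. It preserves a non-degenerate alternating form, so its irreducible orthogonal constituents have even multiplicity. Its irreducible symplectic constituents have finite image, as does any irreducible self-dual Weil representation.

Apply Fact D to the sum of the symplectic constituents, and keep the terms with odd coefficient. We obtain finite extensions $k_i/k$ and irreducible representations $\sigma_i:G_{k_i}\to\mathrm{SL}_2(\mathbb C)$ with finite image. In the self-dual representation $\sigma_A\oplus\bigoplus\operatorname{Ind}\sigma_i$, every self-dual irreducible has even multiplicity. Hence
$$\sigma_A\oplus\bigoplus_i\operatorname{Ind}_{k_i}^k\sigma_i\cong U_0\oplus U_0^\vee\tag{6}$$
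for some $U_0$. Let $F_i\subset k_i$ and $W_i$ be given by Lemma 5.3.

If $A$ is semistable at $v$, then $\sigma_A$ is a sum of characters, and no $W_i$ is needed. These systems are our only use of assumption 3.

**Step 2: making the global residual representation hyperbolic.** Regard $\overline{\mathbb Q}$ as a subfield of $\bar k$, and put $K^h=\overline{\mathbb Q}\cap k$. Then $G_{K^h}=G_k$. Every number field $K_1$ with $K\subset K_1\subset K^h$ has a distinguished place $v_1$ with completion $k$.

Take $K_1$ large enough that $[K_1F_i:K_1]=[k_i:k]$ for all $i$. For this it suffices to adjoin the coefficients of the minimal polynomial over $k$ of a generator of each $F_i$. Then $K_1F_i$ has a single place above $v_1$, with completion $k_i$. Consider the system
$$V=V(A)|_{K_1}\oplus\bigoplus_i\operatorname{Ind}_{K_1F_i}^{K_1}\big(W_i|_{K_1F_i}\big).$$
Its formation commutes with enlarging $K_1$ inside $K^h$.

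Choose an odd prime $q\ne p$. Each irreducible constituent of $U_0\otimes|\cdot|^{1/2}$ is a representation with finite image, twisted by an unramified character. That character takes $q$-adic unit values, because the constituent occurs in $V_q$. Replace each such character by the Teichmüller lift of its reduction. By (6), we obtain a representation $U$ of $G_k$ with finite image such that $V_q|_{G_k}$ is congruent to $U\oplus U^\vee(1)$.

Choose a finite Galois extension $M/K_1$ that contains $\mu_q$, splits a reduction of $V_q$, and is such that $U$ factors through $\operatorname{Gal}(M/M\cap K^h)$. Replace $K_1$ by $M\cap K^h$. Now $G_k$ surjects onto $\operatorname{Gal}(M/K_1)$. So $U$ extends to $G_{K_1}$, and the congruence holds over $K_1$.

**Step 3: isolating the place.** With $K_1$ now fixed, choose $\rho_1:G_{K_1}\to S_n$ that restricts to $\rho_v$ at $v_1$. Require it to be trivial at every other place above $p$ and at every place above $q$.

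Lemma 5.2 gives $\Delta(V/X_{\rho_1})\Delta(V/Y_{\rho_1})=1$. Expand this using multiplicativity and inductivity. Then apply Lemma 5.1 to $V(A)$ over $K_1$, and to each $W_i$ over $K_1F_i$. Only the places above $v_1$ contribute, so
$$1=d(V(A);k,\rho_v)\prod_id\big(W_i;k_i,\rho_v|_{G_{k_i}}\big).$$
By Lemma 5.3, each factor indexed by $i$ is 1. Hence $d(V(A);k,\rho_v)=1$. ∎

## 6. Proof of Theorem 1

Choose a polarisation of $A$. Choose a prime $\ell\equiv5\pmod8$ that does not divide its degree and above which $A$ has good reduction. Take $K',R,E,A',F$ as in Theorem 2, and put $G=\operatorname{Gal}(F/K)$.

Let $P\subset G$ be a 2-subgroup. Since $[K':K]$ is odd, we may conjugate $P$ so that $L=F^P$ contains $K'$. Over $L$, the variety $A'$ is a product of Weil restrictions of elliptic curves. By Fact B, it satisfies the parity conjecture. Theorem 2(b) and finiteness of Ш then give
$$\Delta(V(A)/F^P)=1\quad\text{for every 2-subgroup }P\subset G.\tag{7}$$

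Let $n=|G|$, and let $\rho:G_K\to G\subset S_n$ be the regular action. The map $X\mapsto\Delta(V(A)/X_\rho)$ is a homomorphism from the additive group of the Burnside ring $\Omega(S_n)$ to $\{\pm1\}$. It extends uniquely to a homomorphism
$$\mathcal D:\Omega(S_n)\otimes\mathbb Z_{(2)}\to\{\pm1\}.$$

For a finite group $H$, let $O^2(H)$ be its smallest normal subgroup with 2-group quotient. By Dress's theorem [D], the one-point set decomposes as
$$1=\sum_Je_J\quad\text{in }\Omega(S_n)\otimes\mathbb Z_{(2)}.$$
Here $J$ runs over conjugacy classes of subgroups with $O^2(J)=J$. The virtual number of $H$-fixed points of $e_J$ is 1 if $O^2(H)$ is conjugate to $J$, and 0 otherwise. We show that $\mathcal D(e_J)=1$ for every $J$.

*The case $J=1$.* The fixed-point numbers of $e_1$ vanish outside 2-subgroups. Considering a maximal subgroup in its support shows that $e_1$ is a combination of sets $S_n/H$ with $H$ a 2-group. All $G$-stabilisers on such sets are 2-groups. So (7) gives $\mathcal D(e_1)=1$.

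*The case $J\ne1$.* Some odd prime $p$ divides $|J|$. If $\gamma\in S_n$ has order prime to $p$, then $O^2(\langle\gamma\rangle)$ is not conjugate to $J$. Hence the fixed-point number of $\gamma$ on $e_J$ is zero. An odd multiple of $e_J$ is therefore $[X]-[Y]$ for a $p$-relation $(X,Y)$. Proposition 5.4 gives $\mathcal D(e_J)=1$.

It follows that $\Delta(V(A)/K)=\mathcal D(1)=1$. That is,
$$(-1)^{\operatorname{rk}A(K)}=w(A/K).$$
The last sentence of Theorem 1 follows from Step 1 of Proposition 5.4. ∎
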